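\documentclass[10pt, leqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wU}{\widehat U}
\def\dist{\mathrm{dist}}
\def\qed{\hfill$\Box$\par\medskip}
\def\pf{\noindent{\sl Proof.~}}

\begin{document}
\title{\bf Generic behaviour near extinction for the\\ Fast Diffusion Equation on bounded domains,\\ at and below the Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonnegative solutions of $u_\tau=\Delta u^m$ with zero Dirichlet data in a smooth bounded domain of $\RR^d$, $d\ge3$. When $m>m_s=(d-2)/(d+2)$, every solution approaches a separable one at its extinction time $T$. When $m\le m_s$, separable solutions still exist in many domains, and the typical behaviour was not known. We prove that at $m=m_s$, in every domain and with no restriction on the energy, the solution forms exactly one bubble for an open and dense set of initial data. For every $0<m\le m_s$ and every domain, $(T-\tau)^{-1/(1-m)}\|u(\tau)\|_\infty\to\infty$ for a residual set of data. Thus the separable behaviour is generic if and only if $m>m_s$, whatever the shape of the domain. The proof shows that the limit energy of the rescaled flow jumps down at every other datum. It uses a bound on the second eigenvalue of the stationary states which holds in all domains.
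\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the way in which a typical solution of the Fast Diffusion Equation vanishes. The problem is
\begin{equation}\label{FDE}
\left\{\begin{array}{ll}
u_\tau=\Delta(u^m) & \mbox{in } (0,\infty)\times\Omega,\\
u(0,x)=u_0(x) & \mbox{in } \Omega,\\
u(\tau,x)=0 & \mbox{for } \tau>0,\ x\in\partial\Omega,
\end{array}\right.
\end{equation}
where $0<m<1$ and $\Omega\subset\RR^d$, $d\ge3$, is a bounded connected open set with $C^\infty$ boundary. The data range over
\[
X=\{u_0\in C(\overline\Omega):\ u_0\ge0,\ u_0=0 \mbox{ on }\partial\Omega,\ u_0\not\equiv0\}.
\]
With the uniform distance, $X$ is a Baire space. Each solution is positive up to a finite time $T=T(u_0)$ and vanishes afterwards. We put
\[
p=\frac1m,\qquad m_s=\frac{d-2}{d+2},\qquad p_s=\frac{d+2}{d-2}.
\]

\noindent{\bf The rescaled flow and earlier work.} The change of variables
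\begin{equation}\label{resc}
u(\tau,x)=\big[(1-m)(T-\tau)\big]^{\frac1{1-m}}v(t,x),\qquad t=\frac1{1-m}\log\frac T{T-\tau},
\end{equation}
sends the extinction time to $t=\infty$ and gives
\begin{equation}\label{R}
v_t=\Delta(v^m)+v\quad\mbox{in }(0,\infty)\times\Omega,\qquad v=0\quad\mbox{on }\partial\Omega .
\end{equation}
Separable solutions of \eqref{FDE} correspond to $v=V^p$, where $V$ is a {\sl stationary state}, that is, a classical solution of
\begin{equation}\label{LE}
-\Delta V=V^p,\quad V>0\quad\mbox{in }\Omega,\qquad V=0\quad\mbox{on }\partial\Omega .
\end{equation}

For $m>m_s$ the picture is well understood. After the work of Berryman and Holland \cite{BH}, DiBenedetto, Kwong and Vespri \cite{DKV} and Feireisl and Simondon \cite{FS}, it was shown by Bonforte, Grillo and V\'azquez \cite{BGV} that $v^m/V\to1$ uniformly for some stationary state $V$. Sharp rates are now available, see \cite{BF1,Ak,CMS,AM,AIM}.

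For $m\le m_s$ the domain matters. Problem \eqref{LE} has no solution if $\Omega$ is star-shaped. It has one for every $p>1$ in an annulus \cite{KW}, and for $p=p_s$ whenever $\Omega$ has nontrivial $\mathbb Z_2$-homology \cite{BC}. At $m=m_s$ the flow may also concentrate along the {\sl bubbles}
\[
U_{a,\lambda}(x)=[d(d-2)]^{\frac{d-2}4}\Big(\frac{\lambda}{\lambda^2+|x-a|^2}\Big)^{\frac{d-2}2},\qquad -\Delta U_{a,\lambda}=U_{a,\lambda}^{p_s}\quad\mbox{in }\RR^d .
\]
Galaktionov and King \cite{GK} described this in a ball and found a logarithmic correction to the extinction rate. Sire, Wei and Zheng \cite{SWZ} constructed such solutions in general domains. The result closest to ours is due to Jin and Xiong.

\begin{thm}[\cite{JX3}]\label{JX}
Let $m=m_s$ and assume that the energy of the datum is below the level of two bubbles. Then $v^m$ approaches, uniformly in relative error, either a stationary state or a single concentrating bubble.
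\end{thm}

For $m<m_s$ there are the formal asymptotics of King \cite{Ki}, the radial theory in $\RR^d$ of Galaktionov and Peletier \cite{GP}, and partial results on bounded domains in the survey \cite{BF2}.

These works leave three questions open. Which alternative of Theorem \ref{JX} is the typical one? What do solutions of large energy typically do? Can a suitable shape of $\Omega$ make the separable behaviour stable for some $m\le m_s$? We answer them as follows.

\smallskip
\noindent(i) For $m=m_s$, an open and dense set of data produces exactly one bubble, in every domain (Theorem \ref{main1}). For all $m\le m_s$ and in every domain, the rescaled solution is generically unbounded (Theorem \ref{main2}).

\noindent(ii) In Section \ref{sec.stat} we show that the second eigenvalue of any stationary state is smaller than $p_s$. Hence no stationary state is stable when $m\le m_s$.

\noindent(iii) In Section \ref{sec.stab} we show that, at $m=m_s$, bubbles cannot form on top of a stationary state. This supplies a spectral gap along the flow which persists for all large times.

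\noindent(iv) In Section \ref{sec.inst} we turn that gap into a definite loss of energy under arbitrarily small changes of the initial datum. The argument takes place in $H^{-1}$ and does not require the orbit to be compact.

\smallskip
For $m<m_s$ our description is incomplete. We do not identify the profile of the generic solution, and we do not exclude that it approaches an unbounded solution of \eqref{LE}.

\medskip
\noindent{\sc Notations.} We write $\|\cdot\|_q$ for the $L^q$ norm and $G$ for the inverse of the Dirichlet operator $-\Delta$. The space $H=H^{-1}(\Omega)$ carries the product $\langle f,g\rangle=\int f\,Gg$ and the norm $\|\cdot\|$. Orthogonality in $H^1_0(\Omega)$ or $\dot H^1(\RR^d)$ refers to $\int\nabla f\cdot\nabla g$, and functions in $H^1_0(\Omega)$ are extended by zero. We put $U=U_{0,1}$ and $2^*=p_s+1$. The best Sobolev constant is $\mathcal S$, so that $\mathcal S\|f\|_{2^*}^2\le\|\nabla f\|_2^2$, and $E_1=\mathcal S^{d/2}/d$ is the energy of one bubble. An {\sl orbit} is a solution of \eqref{R} obtained from \eqref{resc}. Equivalently, it is a solution whose datum lies in $\Sigma=\{v_0\in X: T(v_0)=1/(1-m)\}$. Along an orbit we always write
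\[
w=v^m,\qquad h=w^{(p+1)/2}.
\]
The known results that we use are stated in the Appendix and labelled (F1)--(F7).

\section{Generic behaviour near extinction}\label{sec.main}

Our first result describes the typical solution at the Sobolev exponent.

\begin{thm}\label{main1}
Let $m=m_s$. There is an open and dense set $\mathcal G\subset X$ with the following property. For every $u_0\in\mathcal G$ there are scales $\lambda(t)\to0$, and points $a(t)$ in a compact subset of $\Omega$, such that
\[
\lim_{t\to\infty}\big\|\nabla\big(v^m(t)-U_{a(t),\lambda(t)}\big)\big\|_{L^2(\RR^d)}=0 .
\]
\end{thm}

The energy of these solutions eventually falls below the level of two bubbles. Theorem \ref{JX} then applies from that time on, and upgrades the convergence to relative error. Its energy assumption can therefore be dropped for generic data, and its first alternative never occurs generically. We do not use Theorem \ref{JX} in the proofs.

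The second result covers the whole range left out in \cite{BGV}.

\begin{thm}\label{main2}
Let $0<m\le m_s$. For all $u_0$ in a residual subset of $X$,
\[
\lim_{\tau\to T^-}(T-\tau)^{-\frac1{1-m}}\|u(\tau)\|_\infty=\infty .
\]
\end{thm}

In an annulus, for instance, separable solutions exist for every $m$. If $m\le m_s$, they attract only a meagre set of data. The same method also selects among the profiles above $m_s$.

\begin{thm}\label{main3}
Let $m_s<m<1$. For all $u_0$ in a residual subset of $X$, the limit of $v^m$ is a stationary state of Morse index one.
\end{thm}

The idea that generic data avoid unstable singularity models is familiar from mean curvature flow \cite{CM,SX}. So is the use of backward uniqueness to reach the unstable directions from the initial time, see \cite{Hen,SX}. The stability of single profiles of \eqref{FDE} was studied by Akagi and Kajikiya \cite{AK}. Two further issues arise here. All stationary states of all domains must be shown to be unstable, and the orbits to be perturbed may have no limit.

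\subsection{The limit energy}

We use the two functionals
\[
J(w)=\frac12\int|\nabla w|^2-\frac1{p+1}\int w_+^{p+1},\qquad
E(v)=\frac1{m+1}\int v^{m+1}-\frac12\|v\|^2 .
\]
Along an orbit, $v_t=-J'(w)$ and $Gv_t=Gv-w$. By the regularity (F4), for $t>0$,
\begin{equation}\label{diss}
\frac{d}{dt}E=-\|v_t\|^2,\qquad \frac d{dt}J=-\frac{4p}{(p+1)^2}\|h_t\|_2^2,\qquad J-E=\frac12\|v_t\|^2 .
\end{equation}

\begin{lem}\label{lem.energy}
Along every orbit, $\int w^{p+1}$, $\int|\nabla w|^2$ and $\|v\|^2$ have a common finite limit $\ell$, and $\|v_t\|\to0$. Both $E$ and $J$ decrease to
\[
\E(u_0):=\Big(\frac12-\frac1{p+1}\Big)\ell .
\]
The function $\E$ is upper semicontinuous on $X$, and $\E(\gamma u_0)=\E(u_0)$ for $\gamma>0$. If $m=m_s$, then $\E\ge E_1$.
\end{lem}

\pf The quotient $\mathcal R=\|\nabla u^m\|_2^2/\|u^m\|_{p+1}^2$ is nonincreasing in time \cite{BH}. Let $\mathcal R_\infty$ be its limit. Since $\frac d{d\tau}\|u\|_{m+1}^{1-m}=-(1-m)\mathcal R$,
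\[
\|v(t)\|_{m+1}^{1-m}=\frac1{T-\tau}\int_\tau^T\mathcal R\ \longrightarrow\ \mathcal R_\infty .
\]
So the first two integrals tend to $\ell=\mathcal R_\infty^{(p+1)/(p-1)}$. Next, $\frac d{dt}\|v\|^2=2\|v\|^2-2\int w^{p+1}$, and $e^{-t}v\to0$ because it is a multiple of $u$. Hence
\[
\|v(t)\|^2=2\int_t^\infty e^{2(t-s)}\Big(\int_\Omega w^{p+1}(s)\Big)ds\longrightarrow\ell .
\]
Thus $E$ and $J$ have the same limit, and $\|v_t\|\to0$ by \eqref{diss}.

The data $u_0$ and $\gamma u_0$ have the same orbit. By (F1) and (F2), the map $u_0\mapsto v(t)\in L^d(\Omega)$ is continuous for each $t$. So $\E=\inf_tE(v(t))$ is upper semicontinuous. Finally, $\mathcal R\ge\mathcal S$ when $m=m_s$. \qed

An upper semicontinuous function on a Baire space is continuous on a residual set. We shall prove that $\E$ is discontinuous at every datum which does not behave as stated in Theorems \ref{main1}--\ref{main3}.

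\section{Stationary states}\label{sec.stat}

For a positive function $f$ with $f^{p-1}\in L^{d/2}(\Omega)$, let $\mu_1(f)\le\mu_2(f)\le\dots$ be the eigenvalues of
\begin{equation}\label{eig}
-\Delta e=\mu f^{p-1}e,\qquad e\in H^1_0(\Omega).
\end{equation}
They depend continuously on $f^{p-1}\in L^{d/2}$. For a stationary state $V$ we have $\mu_1(V)=1$, and the Morse index of $V$ is the number of eigenvalues below $p$.

\begin{prop}\label{prop.hersch}
For every $p>1$, every stationary state satisfies $\mu_2(V)<p_s$. In particular, its Morse index is at least two if $m\le m_s$.
\end{prop}

The test functions below are those of Hersch \cite{Her}, Li and Yau \cite{LY} and El Soufi and Ilias \cite{EI}. For $p=p_s$ the bound is a form of their conformal volume estimate.

\medskip
\pf Let $\Phi=\Phi_{a,\lambda}:\RR^d\to\mathbb S^d$ be the inverse stereographic projection composed with $x\mapsto(x-a)/\lambda$. Then
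\[
|\nabla\Phi|^2=\frac{4d\lambda^2}{(\lambda^2+|x-a|^2)^2}=\frac4{d-2}\,U_{a,\lambda}^{p_s-1}.
\]
By Hersch's lemma, a finite measure on $\mathbb S^d$ without atoms has zero barycentre after a conformal map. Up to a rotation, that map amounts to a choice of $(a,\lambda)$. So we may assume $\int\Phi\,V^{p+1}=0$. Each $V\Phi_i$ is then admissible for $\mu_2$, and by \eqref{LE}
\[
\mu_2\int V^{p+1}\Phi_i^2\le\int|\nabla(V\Phi_i)|^2=\int V^{p+1}\Phi_i^2+\int V^2|\nabla\Phi_i|^2 .
\]
Sum over $i$ and use the equation of $U_{a,\lambda}$:
\[
(\mu_2-1)\int V^{p+1}\le\frac4{d-2}\int U_{a,\lambda}^{p_s-1}V^2
=\frac4{d-2}\int\Big(|\nabla V|^2-U_{a,\lambda}^2\Big|\nabla\frac V{U_{a,\lambda}}\Big|^2\Big).
\]
The quotient $V/U_{a,\lambda}$ is not constant, and $\int|\nabla V|^2=\int V^{p+1}$. Hence $\mu_2<1+4/(d-2)=p_s$. \qed

The next fact is needed only for the openness of $\mathcal G$. Its proof is by moving spheres \cite{LZ}.

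\begin{prop}\label{prop.gap}
Let $p=p_s$. There is $\delta_0>0$ such that $J(V)\ge E_1+\delta_0$ for every stationary state $V$.
\end{prop}

\pf The Sobolev constant is not attained in $\Omega$, so $J(V)>E_1$. Suppose that $J(V_n)\to E_1$. By (F5), a subsequence of $V_n$ is asymptotic to a single bubble. So for large $n$ the state $V=V_n$ has the following property: there is a ball $\overline{B_R}(a)\subset\Omega$ outside which $\int V^{p+1}<c_1:=(\mathcal S/p)^{d/2}$.

For $0<r\le R$ and $|x-a|\ge r$ put
\[
V^r(x)=\Big(\frac r{|x-a|}\Big)^{d-2}V\Big(a+\frac{r^2(x-a)}{|x-a|^2}\Big),\qquad A_r=\{x\in\Omega\setminus\overline{B_r}(a): V>V^r\}.
\]
The function $V^r$ is a positive solution of the same equation. Test the difference of the equations with $(V-V^r)_+\in H^1_0(\Omega\setminus\overline{B_r}(a))$. The Sobolev and H\"older inequalities show that either $A_r=\emptyset$ or $\int_{A_r}V^{p+1}\ge c_1$. In particular $A_R=\emptyset$.

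The set of $r\in(0,R]$ with $A_r=\emptyset$ is closed. It is also open. Indeed, $V\le V^r$ implies $V<V^r$ in $\Omega\setminus\overline{B_r}(a)$ by the strong maximum principle, so that $|A_{r'}|\to0$ as $r'\to r$. Hence $V\le V^r$ for all $r\le R$. Letting $r\to0$ gives $V=0$, a contradiction. \qed

\section{Stabilization and bubbling}\label{sec.stab}

\begin{thm}\label{thm.dich}
{\rm(a)} Let $0<m<1$. If $\liminf_{t\to\infty}\|v(t)\|_\infty<\infty$, then $v$ is bounded and $w(t)$ converges in $H^1_0(\Omega)$ to a stationary state.

\noindent{\rm(b)} Let $m=m_s$. Then either $w(t)$ converges in $H^1_0(\Omega)$ to a stationary state, or $w(t)\rightharpoonup0$ and $\E(u_0)=kE_1$ for an integer $k\ge1$.
\end{thm}

Part (a) is a variant of the theorem of Feireisl and Simondon \cite{FS}, which rests on the \L ojasiewicz--Simon method \cite{Sim}. For part (b) we follow the strategy of Brendle \cite{Br} for the Yamabe flow, which was adapted in \cite{JX2} to \eqref{FDE} with a lower order term. The point is that the interaction between a bubble and a positive background lowers the energy.

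\subsection{No concentration near the boundary}

We use reflections in spheres, as in \cite{dFLN,Ye}.

\begin{lem}\label{lem.collar}
Let $m=m_s$. For each orbit there is $\rho>0$ such that, whenever {\rm(F5)} is applied to $w(t_n)$ with $t_n\to\infty$, all the centres satisfy $\dist(a_{i,n},\partial\Omega)\ge\rho/2$ for large $n$.
\end{lem}

\pf Let $2\rho_0$ be the radius of a uniform exterior ball. Fix $x_0\in\partial\Omega$, with outer normal $\nu$, and put $y=x_0+\rho_0\nu$. For $\rho_0<r\le\rho_0+\rho$ let
\[
D=\Omega\cap B_r(y),\qquad x^*=y+\frac{r^2(x-y)}{|x-y|^2},\qquad w^*(t,x)=\Big(\frac r{|x-y|}\Big)^{d-2}w(t,x^*).
\]
For $x\in D$, the segment $[x,x^*]$ lies within $O(\sqrt\rho)$ of $x_0$, and its direction is within $O(\sqrt\rho)$ of $-\nu$. By (F4), $w(1,\cdot)$ belongs to $C^1(\overline\Omega)$ and has nonzero normal derivative. So if $\rho$ is small, uniformly in $x_0$, the segment lies in $\Omega$ and $|\cdot-y|^{(d-2)/2}w(1,\cdot)$ increases along it. This means that $w\le w^*$ in $D$ at $t=1$.

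Since $p=p_s$, both functions solve $(w^p)_t=\Delta w+w^p$ in $D$. Moreover $w\le w^*$ on $\partial D$. By comparison, $w\le w^*$ in $D$ for all $t\ge1$. Varying $r$, we find that $s\mapsto(\rho_0+s)^{(d-2)/2}w(t,x_0-s\nu)$ is nondecreasing on $[0,\rho]$. Hence
\[
\nabla w\cdot\nabla\dist(\cdot,\partial\Omega)\ge-Cw\qquad\mbox{where }\dist(\cdot,\partial\Omega)<\rho,\ t\ge1 .
\]
Suppose a centre stays within $\rho/2$ of $\partial\Omega$ along a subsequence. Rescale this inequality around it and take the weak limit. We get $e\cdot\nabla U\ge0$ in $\RR^d$ for some unit vector $e$, which is false. \qed

\subsection{A gradient inequality in the presence of bubbles}

\begin{lem}\label{lem.loj}
For each stationary state $V$ there is $\theta\in(0,1]$ with the following property. Let $t_n\to\infty$ and $w_n=w(t_n)\to V$ in $L^2(\Omega)$. Assume that $m=m_s$ or that $\|w_n\|_\infty$ is bounded. Then, along a subsequence,
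\[
J(w_n)-\E(u_0)\le C\delta_n^{1+\theta},\qquad \delta_n:=\|v_t(t_n)\| .
\]
\end{lem}

\pf If $m=m_s$, Lemma \ref{lem.energy} allows us to apply (F5). This gives $k\ge0$ bubbles and $\E=J(V)+kE_1$. By Lemma \ref{lem.collar} their centres stay in a compact subset of $\Omega$. If $\|w_n\|_\infty$ is bounded, then $w_n=G(w_n^p)-Gv_t(t_n)\to V$ in $H^1_0$. In that case we set $k=0$, and all terms involving bubbles below are absent. We mostly drop the index $n$.

\medskip
\noindent{\sc Step 1.} {\sl Reduction near $V$.} Let $Z$ be the span of the eigenfunctions of \eqref{eig} with $f=V$ and $\mu\le p$. Let $\pi$ be the orthogonal projection of $H^1_0$ onto $Z$. Every $e\in Z$ satisfies $|e|\le C\|\nabla e\|_2V$, by Hopf's lemma. The map $f\mapsto G(f^p)=G(V^p(f/V)^p)$ is analytic near $V$ in the space of $C^1(\overline\Omega)$ functions vanishing on $\partial\Omega$. The implicit function theorem gives, for small $z\in Z$, analytic families $V_z\in V+z+Z^\perp$ and $e_z\in Z$ such that
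\begin{equation}\label{LS}
-\Delta V_z=V_z^p+V^{p-1}e_z,\qquad V_0=V,\qquad e_0=0 .
\end{equation}
In particular $V_z/V\to1$ uniformly as $z\to0$. The function $\Gamma(z)=J(V_z)$ is analytic. By the \L ojasiewicz inequality there is $\theta\in(0,1]$ such that, for small $z$,
\begin{equation}\label{Loj}
|\Gamma(z)-\Gamma(0)|\le C|\nabla\Gamma(z)|^{1+\theta}.
\end{equation}

\noindent{\sc Step 2.} {\sl An approximation of $w$.} Write $U_i=U_{a_i,\lambda_i}$, and let $\wU_i$ be its orthogonal projection onto $H^1_0(\Omega)$. Let $(\alpha_i,a_i,\lambda_i)$ range over the compact set
\[
|\alpha_i-1|\le\tfrac12,\qquad |a_i-a_{i,n}|\le\lambda_{i,n},\qquad |\lambda_i/\lambda_{i,n}-1|\le\tfrac12 ,
\]
and put
\[
z=\pi\Big(w-V-\sum_i\alpha_i\wU_i\Big),\qquad \Theta=V_z+\sum_i\alpha_i\wU_i,\qquad \eta=w-\Theta\in Z^\perp .
\]
The bubbles and their scaled parameter derivatives tend weakly to zero. So $z$ and its scaled derivatives tend to zero, uniformly on this set.

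Choose the parameters to minimize $\|\nabla\eta\|_2$. By (F5) the minimum tends to zero. Taking weak limits at the scale of each bubble, we see that $\alpha_i\to1$, $(a_i-a_{i,n})/\lambda_{i,n}\to0$ and $\lambda_i/\lambda_{i,n}\to1$. So the minimum is interior for large $n$. Consequently the $\dot H^1$ products of $\eta$ with $U_i$, $\lambda_i\partial_{\lambda_i}U_i$ and $\lambda_i\nabla_{a_i}U_i$ are $o(\|\nabla\eta\|_2)$.

Apply \eqref{prof} to $\eta/\|\nabla\eta\|_2$. By (F6) and the definition of $Z$, each weak limit is orthogonal to all eigenfunctions with eigenvalue at most $p$. Hence
\[
p\int w^{p-1}\eta^2\le(1-c)\|\nabla\eta\|_2^2
\]
for some $c>0$ and all large $n$. We also have $(w-s\eta)^{p-1}-w^{p-1}\to0$ in $L^{d/2}$, uniformly for $s\in[0,1]$. Taylor's formula for $J(\Theta)=J(w-\eta)$, with $\|J'(w)\|=\delta$, therefore gives
\begin{equation}\label{A}
J(w)+c\|\nabla\eta\|_2^2\le J(\Theta)+C\delta^2 .
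\end{equation}

\noindent{\sc Step 3.} {\sl The interaction lowers the energy.} Put $I=\sum_{i=1}^k\lambda_i^{(d-2)/2}$. We claim that
\begin{equation}\label{B}
J(\Theta)\le\Gamma(z)+kE_1-cI .
\end{equation}
Only the case $k\ge1$, $p=p_s$ needs a proof. Write $f_0=V_z$ and $f_i=\alpha_i\wU_i$. These functions are positive, so by convexity
\[
\Theta^{p+1}-\sum_if_i^{p+1}=\sum_if_i(\Theta^p-f_i^p)\ge p\sum_{i\ne j}f_i^pf_j .
\]
By the maximum principle, $0\le U_i-\wU_i\le C\lambda_i^{(d-2)/2}$ in $\Omega$. Together with \eqref{LS}, this gives
\[
-\Delta f_0\le(1+o(1))f_0^p,\qquad -\Delta f_i\le(1+o(1))f_i^p+C\lambda_i^{\frac{d-2}2}U_i^{p-1}\quad(i\ge1).
\]
Since $U_i^{p-1}\to0$ in $L^{2d/(d+2)}(\Omega)$, we get
\[
\int\nabla f_i\cdot\nabla f_j\le(1+o(1))\int f_i^pf_j+o(I).
\]
Expanding $J(\Theta)$,
\[
J(\Theta)\le\sum_{i=0}^kJ(f_i)-\Big(\frac p{p+1}-\frac12-o(1)\Big)\sum_{i\ne j}\int f_i^pf_j+o(I).
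\]
The coefficient in brackets is positive, and $\int f_i^pf_0\ge c\lambda_i^{(d-2)/2}$ for $i\ge1$. Finally, $\|\nabla\wU_i\|_2^2\le\mathcal S^{d/2}$ and $\int\wU_i^{p+1}\ge\mathcal S^{d/2}-C\lambda_i^{d-2}$. So $J(f_i)\le E_1+C\lambda_i^{d-2}$, and \eqref{B} follows.

\medskip
\noindent{\sc Step 4.} {\sl The reduced gradient.} We claim that
\begin{equation}\label{C}
|\nabla\Gamma(z)|\le C\big(\delta+I+\|\nabla\eta\|_2^2\big).
\end{equation}
Let $\partial$ be a derivative in $z$ and put $\phi=\partial V_z$. Then $|\phi|\le CV$ and $\partial\Gamma=J'(V_z)\phi$. Put $y=w-V_z$ and $N=w^p-V_z^p-pV_z^{p-1}y$. Differentiating \eqref{LS} in $z$, we obtain
\[
J'(w)\phi-\partial\Gamma(z)=\int V^{p-1}(\partial e_z)\,y-\int\phi N .
\]
The first term on the left is $O(\delta)$. In the first integral $\eta$ does not contribute, because $\eta\in Z^\perp$. The bubbles contribute $O(\sum_i\int_\Omega U_i)=O(I)$.

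For the last integral we have $V|N|\le C\Psi(y)$, where
\[
\Psi(y)=V^{p-1}y^2\quad\mbox{if }|y|\le V,\qquad \Psi(y)=V|y|^p\quad\mbox{if }|y|>V .
\]
This function satisfies $\Psi(y_1+y_2)\le C\Psi(y_1)+C\Psi(y_2)$. Moreover,
\[
\int\Psi(\eta)\le\int\big(V^{p-1}\eta^2+|\eta|^{p+1}\big)\le C\|\nabla\eta\|_2^2,\qquad
\int\Psi(f_i)\le C\int\big(V^pU_i+VU_i^p\big)\le CI .
\]
The first estimate uses the Sobolev inequality if $m=m_s$, and the boundedness of $\eta$ otherwise. This proves \eqref{C}.

\medskip
\noindent{\sc Conclusion.} Combine \eqref{Loj}--\eqref{C} with $\E=\Gamma(0)+kE_1$:
\[
J(w)-\E+c\|\nabla\eta\|_2^2+cI\le C\delta^2+C\big(\delta+I+\|\nabla\eta\|_2^2\big)^{1+\theta}.
\]
As $I$ and $\|\nabla\eta\|_2$ tend to zero, their contributions on the right are absorbed on the left. \qed

\subsection{Proof of Theorem \ref{thm.dich}}

In case (a), take $t_n\to\infty$ with $\|v(t_n)\|_\infty\le M_1$. A subsequence of $w(t_n)$ converges in every $L^q$, $q<\infty$. The limit $V$ solves the stationary equation because $v_t\to0$ in $H$, and it is nonzero by \eqref{orb}. So it is a stationary state. In case (b), if $w(t)\rightharpoonup0$ then (F5) and $\E\ge E_1$ give the second alternative. Otherwise some sequence $w(t_n)$ converges weakly, hence in $L^2$, to a stationary state $V$. In both cases we show that the whole orbit converges to $V$.

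In case (a), put
\[
M_0=C_0\big(\|V^p\|_d+1\big)^{2/(1+m)},\qquad M=1+\max\{eM_1,M_0\},
\]
with $C_0$ as in \eqref{orb}. In case (b), put $M=\infty$. Arguing by contradiction from Lemma \ref{lem.loj}, we find $r,C>0$ such that
\begin{equation}\label{nbhd}
J(w(t))-\E\le C\|v_t\|^{1+\theta}\qquad\mbox{if }t\mbox{ is large},\ \|w(t)-V\|_2\le r,\ \|v(t)\|_\infty\le M .
\end{equation}
Let $[t_n,t^*)$ be the maximal interval on which the last two conditions hold. On it, $\|w^{p-1}\|_{d/2}$ is bounded. By the Sobolev and H\"older inequalities,
\[
\|v_t\|\le C\|w^{p-1}w_t\|_{2d/(d+2)}\le C\|h_t\|_2 .
\]
If $J=\E$ at some time, the orbit is stationary from then on. Otherwise \eqref{diss} and \eqref{nbhd} give $-\frac d{dt}(J-\E)^{\theta/(1+\theta)}\ge c\|h_t\|_2$. Thus
\[
\int_{t_n}^{t^*}\|h_t\|_2\,dt\le C\big(J(w(t_n))-\E\big)^{\frac\theta{1+\theta}}\longrightarrow0\qquad(n\to\infty).
\]
Since $\|w(t)-w(s)\|_{p+1}\le\|h(t)-h(s)\|_2^{2/(p+1)}$, for large $n$ we have $\|w(t)-V\|_2\le r/2$ on the whole interval.

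In case (a), take $r$ so small that $\|v(t)\|_d\le\|V^p\|_d+1$ on the interval. Then \eqref{orb} gives $\|v(t)\|_\infty\le M-1$ there. In both cases it follows that $t^*=\infty$.

So $h$ has finite length in $L^2$, and $w(t)\to V$ in $L^{p+1}$. Then $v\to V^p$ in $L^{2d/(d+2)}$, and $w=Gv-Gv_t\to V$ in $H^1_0$. \qed

\section{Instability of the limit energy}\label{sec.inst}

\begin{thm}\label{thm.inst}
Let $v$ be the orbit of $u_0\in X$. Assume that $m=m_s$ or that $v$ is bounded. Assume also that, for some integer $k\ge2$,
\begin{equation}\label{gap}
\limsup_{t\to\infty}\mu_k(w(t))<p\le\liminf_{t\to\infty}\mu_{k+1}(w(t)).
\end{equation}
Then there is $\delta>0$ such that every neighbourhood of $u_0$ in $X$ contains a datum $\tilde u_0$ with $\E(\tilde u_0)\le\E(u_0)-\delta$.
\end{thm}

One of the $k$ growing modes only changes the extinction time, which is why we need $k\ge2$. We may assume $u_0=v(0)\in\Sigma$. By ``the bounded case'' we mean that $m\ne m_s$ and $v$ is bounded. In both cases $\ell>0$, by Lemma \ref{lem.energy} and \eqref{orb}.

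\subsection{The equation for the difference of two orbits}

Let $\tilde v$ be a second orbit. The difference $z=\tilde v-v$ solves
\begin{equation}\label{eqz}
z_t=\Delta(z/\beta)+z,\qquad \beta=p\int_0^1\big(w+s(\tilde w-w)\big)^{p-1}ds\ge w^{p-1},
\end{equation}
where $z/\beta=\tilde w-w\in H^1_0$. Put
\[
D=\int z^2/\beta=\int(\tilde v-v)(\tilde w-w)\ge c\|\tilde h-h\|_2^2 .
\]
Then $\frac12\frac d{dt}\|z\|^2=\|z\|^2-D$. Hence, for every integer $n\ge1$,
\begin{equation}\label{basic}
\sup_{[n,n+1]}\|z\|\le e\|z(n)\|,\qquad \int_n^{n+1}D\,dt\le C\|z(n)\|^2 .
\end{equation}

For a positive weight $b\in L^{d/2}$, the operator $K_bf=b\,Gf$ is compact, self-adjoint and positive on $H$. Its norm is at most $C\|b\|_{d/2}$. On $[n,n+1]$ we freeze the weight at the {\sl final} time:
\[
b_n=p\,w(n+1)^{p-1},\qquad K_n=K_{b_n}.
\]
The reason for this choice is that the B\'enilan--Crandall bound in \eqref{orb} gives
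\begin{equation}\label{lowerb}
\beta(t)\ge c\,b_n\qquad\mbox{for }t\in[n,n+1].
\end{equation}
The eigenvalues of $K_n^{-1}$ are $\mu_j(w(n+1))/p$. By \eqref{gap} there are constants $1/p<\kappa_-<\kappa_+<1$ such that, for large $n$, the first $k$ of them are at most $\kappa_-$ and the others are at least $\kappa_+$. Let $P_n$ be the spectral projection on the first $k$, and let $P_n^\perp=1-P_n$.

There is $\gamma\in(0,1]$ such that
\begin{equation}\label{mazur}
\|w_1^{p-1}-w_2^{p-1}\|_{d/2}\le C\big\|w_1^{(p+1)/2}-w_2^{(p+1)/2}\big\|_2^{\gamma}.
\end{equation}
This holds on bounded sets of $L^{p+1}$ if $m=m_s$, and on bounded sets of $L^\infty$ for every $m$. By \eqref{diss}, $\int_1^\infty\|h_t\|_2^2\,dt<\infty$. So, as $n\to\infty$,
\begin{equation}\label{slow}
\sup_{t\in[n,n+2]}\|p\,w(t)^{p-1}-b_n\|_{d/2}\to0,\qquad \|P_{n+1}-P_n\|\to0 .
\end{equation}
The second limit follows from the first and the uniform spectral gap.

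\subsection{Growth inside a cone}

Let $\Lambda_\pm=e^{1-\kappa_\pm}$, so that $\Lambda_->\Lambda_+>1$. Define the cones
\[
\mathcal C_n=\{f\in H:\ \|P_n^\perp f\|\le\|P_nf\|\}.
\]

\begin{lem}\label{lem.step}
Given $\ve,M'>0$, there are $\eta>0$ and $N$ with the following property. Let $n\ge N$ and $\|z(n)\|\le\eta$. Assume that on $[n,n+1]$ we have $\|\tilde v\|_{m+1}\le M'$ if $m=m_s$, or $\|\tilde v\|_\infty\le M'$ in the bounded case. Then, for $j=n$ and $j=n+1$,
\begin{align*}
\|P_jz(n+1)\|&\ge\Lambda_-\|P_nz(n)\|-\ve\|z(n)\|,\\
\|P_j^\perp z(n+1)\|&\le\Lambda_+\|P_n^\perp z(n)\|+\ve\|z(n)\| .
\end{align*}
\end{lem}

\pf By \eqref{basic} and \eqref{slow} it suffices to treat $j=n$. We drop the index $n$ from $b$, $K$ and $P$. Put $\omega(t)=\|\beta(t)-b\|_{d/2}$. Since $|\beta-pw^{p-1}|\le p|\tilde w^{p-1}-w^{p-1}|$, the estimates \eqref{basic}, \eqref{mazur} and \eqref{slow} give
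\begin{equation}\label{omega}
\int_n^{n+1}\omega\,dt\le C\eta^\gamma+o(1)\qquad(N\to\infty).
\end{equation}

Let $\phi=GK^{-1}Pz=(Pz)/b$, so that $\|\nabla\phi\|_2\le\|z\|$. From \eqref{eqz},
\[
\frac12\frac d{dt}\|Pz\|^2=\|Pz\|^2-\langle K^{-1}Pz,Pz\rangle-\mathcal N,\qquad \mathcal N=\int z\phi\,\frac{b-\beta}\beta .
\]
By \eqref{lowerb}, $(b-\beta)^2/\beta\le C|b-\beta|$. The Cauchy--Schwarz and Sobolev inequalities then give $|\mathcal N|\le C(\omega D)^{1/2}\|z\|$.

Next we bound $D$ from below. For every $\psi\in H^1_0$,
\[
D\ge2\int z\psi-\int\beta\psi^2\ge2\int z\psi-\int b\psi^2-C\omega\|\nabla\psi\|_2^2 .
\]
Choose $\psi=G(K^{-1}Pz+\kappa_+P^\perp z)$. This yields
\[
D\ge\langle K^{-1}Pz,Pz\rangle+\kappa_+\|P^\perp z\|^2-C\omega\|z\|^2 .
\]
Using $\|P^\perp z\|^2=\|z\|^2-\|Pz\|^2$, we arrive at
\begin{align*}
\frac12\frac d{dt}\|Pz\|^2&\ge(1-\kappa_-)\|Pz\|^2-|\mathcal N|,\\
\frac12\frac d{dt}\|P^\perp z\|^2&\le(1-\kappa_+)\|P^\perp z\|^2+|\mathcal N|+C\omega\|z\|^2 .
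\end{align*}
By \eqref{basic} and \eqref{omega}, the error terms integrate over $[n,n+1]$ to an arbitrarily small multiple of $\|z(n)\|^2$. The lemma follows. \qed

In the bounded case we set
\[
M=\max\Big\{2\sup_t\|v(t)\|_\infty,\ C_0\big(\sup_t\|v(t)\|_d+1\big)^{2/(1+m)}\Big\}.
\]

\begin{lem}\label{lem.escape}
There are $\eta,\delta>0$ such that the following holds for all large integers $N$. Suppose that
\[
z(N)\in\mathcal C_N,\qquad 0<\|z(N)\|\le\eta,\qquad E(\tilde v(N))\le E(v(N))+\delta .
\]
In the bounded case suppose also that $\|\tilde v(N)\|_\infty\le M$. Then $\lim_{t\to\infty}E(\tilde v(t))\le\E(u_0)-\delta$.
\end{lem}

\pf Fix $\ve=(\Lambda_--\Lambda_+)/4$. We shall have $\eta,\delta\le1$. We first check that Lemma \ref{lem.step} applies, with $M'$ independent of $\eta$ and $N$, as long as $\|z(n)\|\le\eta$.

If $m=m_s$, then $E(\tilde v)$ is bounded above for $t\ge N$, and $\|\tilde v\|\le\|v\|+e$ on $[n,n+1]$. So $\|\tilde v\|_{m+1}$ is bounded there.

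In the bounded case, assume inductively that $\|\tilde v(n)\|_\infty\le M$. Then $\tilde v\le eM$ on $[n,n+1]$. By \eqref{basic} there is $s\in[n,n+\frac12]$ with $\|\tilde h(s)-h(s)\|_2\le C\eta$. For small $\eta$ this implies $\|\tilde v(s)\|_d\le\sup_t\|v(t)\|_d+1$. Then \eqref{orb} gives $\|\tilde v(n+1)\|_\infty\le M$.

Now let $z(n)\in\mathcal C_n$ and $\|z(n)\|\le\eta$. Since $\|z(n)\|\le\sqrt2\|P_nz(n)\|$, Lemma \ref{lem.step} gives
\[
z(n+1)\in\mathcal C_{n+1},\qquad \|P_jz(n+1)\|\ge\Lambda_+\|P_nz(n)\|\quad(j=n,\,n+1).
\]
As $\Lambda_+>1$, there is a first $n\ge N$ with $\|z(n+1)\|>\eta$. For this $n$ we have $\|z(n)\|\ge\eta/e$, and therefore
\[
\|z(n+1)-z(n)\|\ge(\Lambda_+-1)\|P_nz(n)\|\ge\frac{(\Lambda_+-1)\eta}{e\sqrt2}.
\]
Put $\delta=(\Lambda_+-1)^2\eta^2/(16e^2)$. The last inequality implies
\[
\int_n^{n+1}\big(\|v_t\|^2+\|\tilde v_t\|^2\big)dt\ge4\delta .
\]
Take $N$ so large that $E(v(N))\le\E(u_0)+\delta$. By \eqref{diss}, $v$ contributes at most $\delta$ to this integral. So $E(\tilde v)$ drops by at least $3\delta$ from a value at most $\E(u_0)+2\delta$. \qed

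\subsection{Entering the cone: proof of Theorem \ref{thm.inst}}

Fix a large $N$ and a small $\sigma\in(0,1)$. Since $v(\sigma)\to u_0$ in $X$ as $\sigma\to0$, it is enough to find data in $\Sigma$, arbitrarily close to $v(\sigma)$, to which Lemma \ref{lem.escape} applies. We prescribe these data at time $\sigma$.

Let $b(t)=p\,w(t)^{p-1}$. Let $\Pi:H\to H$ be the solution map, from time $\sigma$ to time $N$, of
\begin{equation}\label{lin}
\zeta_t=\Delta(\zeta/b)+\zeta .
\end{equation}
By (F4), $|b_t|\le Cb$ on $[\sigma,N]$. So $\Pi$ has dense range by (F7).

\medskip
\noindent{\sc Step 1.} {\sl The direction of $v$.} A direct computation shows that
\[
\zeta=v_t+e^{(1-m)(t-\sigma)}(v-v_t)
\]
solves \eqref{lin} with $\zeta(\sigma)=v(\sigma)$. Thus $\Pi v(\sigma)$ is a positive multiple of $v(N)+O(\|v_t(N)\|)$.

From $Gv=w+Gv_t$ we get $K_{b(N)}v=pv+K_{b(N)}v_t$ at time $N$. With \eqref{slow} this gives $\|(K_N-p)v(N)\|\to0$. On the range of $P_N^\perp$ the spectrum of $K_N$ is at most $1/\kappa_+<p$. Hence $\|P_N^\perp v(N)\|\to0$, while $\|v(N)\|^2\to\ell>0$. So for large $N$, uniformly in $\sigma$, the unit vector $g_1=\Pi v(\sigma)/\|\Pi v(\sigma)\|$ satisfies $\|P_N^\perp g_1\|\le1/10$.

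\medskip
\noindent{\sc Step 2.} {\sl A second direction.} Since $k\ge2$, the range of $P_N$ contains a unit vector $g$ orthogonal to $g_1$. By density, there is $\psi\in C_c^\infty(\Omega)$ such that $g_2=\Pi(\psi v(\sigma))$ satisfies $\|g_2-g\|\le1/10$. For every $s\in\RR$,
\[
\|P_N^\perp(g_2+sg_1)\|\le\frac{1+|s|}{10},\qquad \|g_2+sg_1\|\ge\frac9{10}\sqrt{1+s^2}.
\]
So $g_2+sg_1$ is a nonzero interior point of $\mathcal C_N$.

\medskip
\noindent{\sc Step 3.} {\sl The perturbed orbit.} For small $\ve>0$ put
\[
\tilde v(\sigma)=c_\ve(1+\ve\psi)v(\sigma),
\]
with $c_\ve>0$ chosen so that $\tilde v(\sigma)\in\Sigma$. The extinction time is monotone and homogeneous in the datum, so $c_\ve=1+O(\ve)$.

Compare $\tilde v$ with the solutions of \eqref{R} starting from $(1\pm C\ve)v(\sigma)$. These are obtained from $v$ by the scaling in (F1). By (F4) it follows that $\tilde v/v\to1$, and so $\beta/b\to1$, uniformly on $[\sigma,N]\times\Omega$ as $\ve\to0$.

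Along a sequence $\ve\to0$ we have $(c_\ve-1)/\ve\to s_0$ for some $s_0\in\RR$. Let $\zeta$ solve \eqref{lin} with $\zeta(\sigma)=(\psi+s_0)v(\sigma)$, and put $y=z/\ve-\zeta$. Then $y(\sigma)\to0$ in $H$. Subtracting \eqref{lin} from \eqref{eqz},
\[
\frac12\frac d{dt}\|y\|^2=\|y\|^2-\int\frac{y^2}\beta-\int y\zeta\Big(\frac1\beta-\frac1b\Big)
\le\|y\|^2+C\Big\|\frac\beta b-1\Big\|_\infty^2\int\frac{\zeta^2}b .
\]
Hence $z(N)/\ve\to\zeta(N)$, which has the form $g_2+sg_1$. For small $\ve$ in the sequence, all the assumptions of Lemma \ref{lem.escape} hold. So $\E(\tilde v(\sigma))\le\E(u_0)-\delta$, with $\delta$ independent of $\sigma$ and $\ve$. \qed

\subsection{Proof of Theorems \ref{main1}, \ref{main2} and \ref{main3}}

Let $X_0$ be the set of points where $\E$ is continuous. It is residual by Lemma \ref{lem.energy}. Let $u_0\in X_0$.

Suppose that $m=m_s$ or that $v$ is bounded, and that $w(t)\to V$ in $H^1_0$ for a stationary state $V$. Then $w^{p-1}\to V^{p-1}$ in $L^{d/2}$, so $\mu_j(w(t))\to\mu_j(V)$ for every $j$. If the Morse index $k$ of $V$ were at least two, \eqref{gap} would hold, and Theorem \ref{thm.inst} would contradict $u_0\in X_0$. Therefore
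\begin{equation}\label{star}
\mbox{such a limit $V$ has Morse index one.}
\end{equation}

If $m>m_s$, every orbit is bounded \cite{DKV}. Theorem \ref{thm.dich}(a) and \eqref{star} prove Theorem \ref{main3}.

If $m\le m_s$, Proposition \ref{prop.hersch} shows that no stationary state has Morse index one. By Theorem \ref{thm.dich}(a) and \eqref{star}, $\|v(t)\|_\infty\to\infty$. This is Theorem \ref{main2}.

Finally let $m=m_s$. For the same reason, the first alternative of Theorem \ref{thm.dich}(b) is excluded. So $w(t)\rightharpoonup0$ and $\E(u_0)=kE_1$. Every sequence $t_n\to\infty$ then has a subsequence along which (F5) holds with $V=0$ and exactly $k$ bubbles.

We verify \eqref{gap} along such a subsequence. On the span of the projected bubbles $\wU_1,\dots,\wU_k$, the forms $\int|\nabla\eta|^2$ and $\int w_n^{p-1}\eta^2$ both have matrix $\mathcal S^{d/2}\mathrm{Id}+o(1)$. On its orthogonal complement, \eqref{prof} and (F6) give
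\[
\int w_n^{p-1}\eta^2\le\Big(\frac1p+o(1)\Big)\int|\nabla\eta|^2 .
\]
By the min-max principle,
\[
\limsup_{t\to\infty}\mu_k(w(t))\le1,\qquad \liminf_{t\to\infty}\mu_{k+1}(w(t))\ge p .
\]
Theorem \ref{thm.inst} now forces $k=1$. Hence the set
\[
\mathcal G=\{u_0\in X:\ \E(u_0)=E_1\}
\]
contains $X_0$, and is dense.

By Theorem \ref{thm.dich}(b) and Proposition \ref{prop.gap}, $\E$ takes no value strictly between $E_1$ and $E_1+\min\{\delta_0,E_1\}$. Since $\E\ge E_1$ is upper semicontinuous, $\mathcal G$ is open.

For $u_0\in\mathcal G$, every decomposition (F5) of the orbit consists of one bubble and nothing else. By Lemma \ref{lem.collar} its centre stays away from $\partial\Omega$. This proves Theorem \ref{main1}. \qed

\section{Appendix}

\subsection{Facts on the parabolic problem}

These hold for all $0<m<1$. General references are \cite{Vaz,BF2}.

\medskip
\noindent(F1) For $u_0\in X$, Problem \eqref{FDE} has a unique bounded weak solution, and it is continuous on $[0,\infty)\times\overline\Omega$ \cite{DB}. The flow preserves order, is a contraction in $L^1$, and does not increase $\|u\|_\infty$. If $u$ is a solution, so is $\gamma u(\gamma^{m-1}\tau,x)$. Hence $T(\gamma u_0)=\gamma^{1-m}T(u_0)$.

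\medskip
\noindent(F2) One has
\[
T(u_0)\le C\|u_0\|_d^{1-m},\qquad \|u(\tau)\|_\infty\le C\tau^{-1/(1+m)}\|u_0\|_d^{2/(1+m)} .
\]
It follows that $T$ is continuous on $X$. Indeed, if $u_{0,n}\to u_0$, then $u_n(\tau)\to u(\tau)$ in $L^d$ by (F1). So $\liminf T(u_{0,n})\ge T$, while $T(u_{0,n})\le T+C\|u_n(T)\|_d^{1-m}\to T$.

\medskip
\noindent(F3) The B\'enilan--Crandall inequality $u_\tau\le u/((1-m)\tau)$ holds.

\medskip
\noindent(F4) Locally uniformly in $0<\tau<T$, the function $u^m$ is comparable to $\dist(x,\partial\Omega)$, and $u^m$ and all its time derivatives belong to $C^2(\overline\Omega)$ \cite{DKV,JX1}. In particular, $u_\tau/u$ is bounded on compact subintervals of $(0,T)$.

\medskip
For an orbit, (F1)--(F3) translate into
\begin{equation}\label{orb}
\begin{gathered}
\|v(t)\|_d\ge c>0,\qquad \|v(t+s)\|_\infty\le e^s\|v(t)\|_\infty\quad(s\ge0),\\
\|v(t+s)\|_\infty\le C_0\|v(t)\|_d^{2/(1+m)}\quad(\tfrac12\le s\le1),\qquad v_t\le Cv\quad(t\ge1),
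\end{gathered}
\end{equation}
with constants depending only on $m$ and $\Omega$.

\subsection{Facts on the critical elliptic problem}

Here $p=p_s$.

\medskip
\noindent(F5) (Struwe \cite{St}; see also \cite{BC}.) Let $0\le w_n\in H^1_0(\Omega)$, with $J(w_n)$ bounded and $J'(w_n)\to0$ in $H$. Along a subsequence,
\[
w_n=V+\sum_{i=1}^kU_{a_{i,n},\lambda_{i,n}}+o(1)\quad\mbox{in }\dot H^1(\RR^d),\qquad J(w_n)\to J(V)+kE_1 .
\]
Here $k\ge0$, $V$ is zero or a stationary state, and $\dist(a_{i,n},\partial\Omega)/\lambda_{i,n}\to\infty$ with $a_{i,n}\in\Omega$. For $i\ne j$,
\[
\frac{\lambda_{i,n}}{\lambda_{j,n}}+\frac{\lambda_{j,n}}{\lambda_{i,n}}+\frac{|a_{i,n}-a_{j,n}|^2}{\lambda_{i,n}\lambda_{j,n}}\to\infty .
\]

We use the following consequence. Let $\eta_n$ be bounded in $H^1_0$. Pass to a subsequence along which $\eta_n\rightharpoonup\eta^0$ and $\lambda_{i,n}^{(d-2)/2}\eta_n(a_{i,n}+\lambda_{i,n}\,\cdot)\rightharpoonup\eta^i$. Then
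\begin{equation}\label{prof}
\begin{gathered}
\sum_{i=0}^k\|\nabla\eta^i\|_2^2\le\liminf_{n\to\infty}\|\nabla\eta_n\|_2^2,\\
\int w_n^{p-1}\eta_n^2\longrightarrow\int_\Omega V^{p-1}(\eta^0)^2+\sum_{i=1}^k\int_{\RR^d}U^{p-1}(\eta^i)^2 .
\end{gathered}
\end{equation}
The first relation is Bessel's inequality, since functions placed at different bubbles are asymptotically orthogonal. For the second, note that
\[
w_n^{p-1}-V^{p-1}-\sum_iU_{a_{i,n},\lambda_{i,n}}^{p-1}\to0\quad\mbox{in }L^{d/2},
\]
and that $\eta\mapsto\int b\eta^2$ is weakly continuous for $b\in L^{d/2}$. With $k=0$, \eqref{prof} holds for any $p$ as soon as $w_n^{p-1}\to V^{p-1}$ in $L^{d/2}$.

\medskip
\noindent(F6) (See \cite{BE}.) The problem $-\Delta e=\mu U^{p-1}e$ in $\dot H^1(\RR^d)$ has discrete spectrum. Its first eigenvalue is $1$, with eigenspace spanned by $U$. The next one is $p$, with eigenspace spanned by the derivatives of $U_{a,\lambda}$ in $a$ and $\lambda$ at $(0,1)$.

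\subsection{Backward uniqueness}

\noindent(F7) (Lions and Malgrange \cite{LM}.) Let $\mathcal W\subset H$ be a Hilbert space, densely and continuously embedded. Let $q(t;\cdot,\cdot)$ be bounded, symmetric, coercive forms on $\mathcal W$, of class $C^1$ in $t\in[\sigma,N]$. Then the problem
\[
\langle\zeta_t,y\rangle+q(t;\zeta,y)=\langle\zeta,y\rangle\qquad\mbox{for all }y\in\mathcal W
\]
is well posed in $H$, with solutions in $L^2(\sigma,N;\mathcal W)$, and its solution map is injective.

The adjoint map is the solution map of the time-reversed family of forms, so it is injective too. Hence the solution map has dense range. For \eqref{lin} we take $q(t;\zeta,y)=\int\zeta y/b(t)$ and $\mathcal W=L^2(\Omega,dx/b(\sigma))$.

\end{document}
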